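# Closed strings are single-valued open strings in every genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the integrals over the positions of vertex operators in open and closed string theory on a Riemann surface of arbitrary genus. We prove that every coefficient of the low-energy expansion of an open string integral is a polynomial in multiple zeta values of the surface. The same polynomial, evaluated on their single-valued versions, is the corresponding coefficient of a closed string integral. The result is exact in the moduli. It holds for any number and ordering of points on any number of boundaries, and it includes kinematic poles. In particular it evaluates all modular graph tensors of all genera.

## 1. Introduction

### 1.1 Open and closed strings

At genus zero, open string integrals expand in multiple zeta values (MZVs). The closed string integrals are obtained from them by replacing each $\zeta(\mathbf k)$ with Brown's single-valued $\zeta^{\rm sv}(\mathbf k)$ [6, 8]. This was conjectured in [22, 24] and proved in [9, 20, 25].

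Zerbini's thesis [27] gives evidence for a similar relation between elliptic MZVs and modular graph functions, and ends by asking for an extension to higher genus. At genus one the relation was made into a conjecture by Broedel, Schlotterer and Zerbini [5]. Gerken, Kleinschmidt, Mafra, Schlotterer and Verbeek [18] extended it to ordered integrals with kinematic poles. Zagier and Zerbini [26] proved it for the Laurent polynomials of two-vertex graphs.

In higher genus one now has integration kernels [3, 15], Fay identities [2, 14], MZVs [1], and modular graph functions and tensors [12, 13]. Baune, Broedel and Moeckli [4] recently constructed single-valued polylogarithms in one variable. They raised the problem of defining single-valued higher-genus MZVs and relating them to modular graph functions. To our knowledge, no single-valued relation between open and closed strings has been formulated for genus at least two. We formulate and prove one in every genus.

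### 1.2 Multiple zeta values of a Riemann surface

Let $C$ be a compact Riemann surface of genus $g\ge1$. Let $S\subset C$ be a finite set containing a point $p$, with a local parameter at each of its points. Choose standard generators $A_I,B_I$ of $\pi_1(C,p)$.

Let $\Omega\to C$ be the Schottky covering, in which the $A_I$ lift to closed curves. The surface $\Omega$ is planar, and its group $F$ is free on the images $\gamma_I$ of the $B_I$. We fix a lift of $p$, write $\tilde S$ for the preimage of $S$, and write $t_a$ for the local parameter at $a\in\tilde S$. We normalize the abelian differentials by $\oint_{A_J}\omega_I=2\pi i\,\delta_{IJ}$ and set
$$u_I(x)=\int_p^x\omega_I,\qquad T_{IJ}=\oint_{B_J}\omega_I .$$
Thus $T=2\pi i\tau$ and $T+\overline T=-4\pi\operatorname{Im}\tau$ are invertible.

Let $X_n\subset\Omega^n$ consist of the tuples whose images in $C$ are distinct and avoid $S$. A function or form is *unipotent* if it is killed by a power of the augmentation ideal of $F^n$.

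**Definition 1.1.** We denote by $\mathcal A_n$ the $\mathbb Q$-vector space of closed unipotent meromorphic 1-forms on $\Omega^n$ that are holomorphic on $X_n$, have simple poles, and have periods in $2\pi i\mathbb Q$. We denote by $\mathcal A_n^k$ the span of their $k$-fold wedge products.

A smooth function on $X_n$ is *tame* if it is unipotent and, locally on $\Omega^n$, grows at most like a power of the logarithm of the distance to $\Omega^n\setminus X_n$.

For a function that behaves like a polynomial in $\log t$ or $\log|t|^2$ as $t\to0$, we write $\operatorname{Reg}$ for the constant term of this polynomial.

Let $\beta$ be a path in $\Omega\setminus\tilde S$ from $a\in\tilde S$ to $b\in\tilde S$. For words $w$ with letters in $\mathcal A_1$, we define holomorphic functions $L(w)$ along $\beta$ and tame functions $\mathcal L(w)$. Both equal $1$ on the empty word, and
$$dL(\theta w)=\theta L(w),\qquad \partial\mathcal L(\theta w)=\theta\mathcal L(w),\qquad \operatorname{Reg}_aL(\theta w)=\operatorname{Reg}_a\mathcal L(\theta w)=0 .$$
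Proposition 3.2 shows that $\mathcal L(w)$ exists and is unique. The *MZVs* and *single-valued MZVs of the surface* are
$$\zeta_\beta(w)=\operatorname{Reg}_bL(w),\qquad \zeta^{\rm sv}_\beta(w)=\operatorname{Reg}_b\mathcal L(w).$$
The letters are labelled by rational cohomology classes (Lemma 2.1). These values are therefore functions on the Teichmüller space of $(C,S)$ with tangent vectors at $S$.

**Definition 1.2.** We denote by $\mathcal R$ the $\mathbb Q$-algebra of pairs of functions on this Teichmüller space generated by
$$\big(\zeta_\beta(w),\zeta_\beta^{\rm sv}(w)\big),\quad\big(\zeta(\mathbf k),\zeta^{\rm sv}(\mathbf k)\big),\quad(\pi i,0),\quad\Big(\frac1{\det T},\frac1{\det(T+\overline T)}\Big).$$

So $(I,J)\in\mathcal R$ means that one polynomial with rational coefficients gives $I$ on the first entries and $J$ on the second, for all complex structures at once. As at genus zero, the substitution acts on this polynomial and not on its numerical value.

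### 1.3 Main results

Fix smooth arcs in $C$ with endpoints in $S$, where loops are allowed, and lift each to $\Omega$. We require their interiors to be embedded, pairwise disjoint and disjoint from $S$. Ends at the same point must have distinct tangent directions.

Distribute points $z_1,\dots,z_n$ on the arcs, with indices that are consecutive and decreasing along each arc. Let $a_k$ be the initial point of the arc of $z_k$. Let $z_k^+$ be $z_{k-1}$ if this lies on the same arc, and the final point of the arc otherwise. The open string domain is
$$\Delta=\{a_k<z_k<z_k^+\text{ for all }k\}\subset X_n .$$
In Section 2.3 we attach to it an $F^n$-invariant form $\nu_\Delta\in\mathcal A_n^n$, which takes the place of the Parke–Taylor factor.

The closed string propagator $G(x,y)\sim\log|x-y|^2$ is the Arakelov Green function. The open string propagator is
$$P(x,y)=\log E(x,y)+\tfrac12\,(u(x)-u(y))^{t}\,T^{-1}(u(x)-u(y))+\cdots,$$
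where $E$ is the prime form. The omitted terms depend on one point only, so they cancel under momentum conservation; see Section 4.1.

Introduce independent Mandelstam variables $s_{ij}$, where $1\le i\le n$ and either $1\le j<i$ or $j\in S$. For $j\in S$ let $z_j$ be a lift of $j$. We consider
$$I(s)=\int_\Delta\xi\;e^{\sum s_{ij}P(z_i,z_j)},\qquad J(s)=\frac1{(2\pi i)^n}\int_{C^n}\xi^{\rm sv}\,\overline{\nu_\Delta}\;e^{\sum s_{ij}G(z_i,z_j)}.\tag{1.1}$$
In $J$ the differentials are arranged as $\prod_k dz_k\wedge d\bar z_k$.

Here $\xi=\sum f\,\omega$ and $\xi^{\rm sv}=\sum f^{\rm sv}\omega$, where $\omega\in\mathcal A_n^n$ and $(f,f^{\rm sv})$ is a polylogarithm together with its single-valued partner (Definition 3.5). We assume that $\xi^{\rm sv}$ is $F^n$-invariant. For instance, $\xi$ may be a product over $k$ of factors $\omega_I(z_k)$ or $\partial_{z_k}P(z_k,z_j)$ whose edges $k\to j$ form a forest. Then $\xi^{\rm sv}$ is the same product with $G$ in place of $P$.

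Let $K$ run over the subsets of $\{1,\dots,n\}\sqcup S$ with at least two elements, at most one of which is in $S$. Put $s_K=\sum_{\{i,j\}\subset K}s_{ij}$.

**Theorem 1.3.** *The integrals (1.1) converge for $\operatorname{Re}s_{ij}>0$. For some $N$, the pair*
$$\Big(\prod_Ks_K^N\Big)\cdot\big(I(s),J(s)\big)$$
*extends holomorphically to $s=0$, and all its Taylor coefficients belong to $\mathcal R$.*

The proof is an algorithm, and it uses only topological data.

Now take $S=\{p\}$, and let $\Gamma$ be a graph on $\{1,\dots,n\}$ without self-edges. Its modular graph tensor and the open string counterpart are
$$D_\Gamma=\int_{C^n}\prod_{ij\in\Gamma}G(z_i,z_j)\prod_k\frac{\omega_{I_k}(z_k)\wedge\overline{\omega_{J_k}(z_k)}}{2\pi i},$$
$$B_\Gamma=\int_{B_{J_1}\times\dots\times B_{J_n}}\prod_{ij\in\Gamma}P(z_i,z_j)\prod_k\omega_{I_k}(z_k).$$
A branch of $P$ is chosen for each ordering of the points. Contracting indices with $(\operatorname{Im}\tau)^{-1}$ gives the higher-genus modular graph functions, among them the Kawazumi–Zhang invariant.

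**Corollary 1.4.** *In every genus and for every graph, $(B_\Gamma,D_\Gamma)\in\mathcal R$, and only the paths $B_1,\dots,B_g$ are needed.*

**Corollary 1.5.** *For $S=\{p\}$, every $D_\Gamma$ and every closed string coefficient in Theorem 1.3 is a polynomial with rational coefficients in the following quantities:*

- *the values $\zeta_{A_I}(w)$, $\zeta_{B_I}(w)$ and their complex conjugates;*
- *classical single-valued MZVs;*
- *$(2\pi i)^{-1}$ and $\det(T+\overline T)^{-1}$.*

### 1.4 Content

Section 2 studies the forms $\mathcal A_n$ and constructs $\nu_\Delta$. Section 3 develops holomorphic and single-valued polylogarithms in several variables side by side. Section 4 proves Theorem 1.3, and Section 5 derives its consequences.

Several ideas come from genus zero and one. We find primitives by fibration, as in [7]. We integrate one point at a time by Stokes' theorem, as in [20, 23]. The duality between domains and forms is from [9, 18], and averaging over the covering group goes back to [3, 10]. The main new point is to require single-valuedness only on $\Omega$, together with unipotence under $F$. These conditions restore the existence and uniqueness statements on which the genus zero proof depends.

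## 2. Differential forms on the Schottky covering

### 2.1 Definition and first properties

**Lemma 2.1.** *Let $\Sigma\subset C$ be finite and non-empty, with preimage $\tilde\Sigma$. Taking periods identifies the unipotent meromorphic 1-forms on $\Omega$ having at most simple poles, all in $\tilde\Sigma$, with the unipotent classes in $H^1(\Omega\setminus\tilde\Sigma,\mathbb C)$. The form with a given class depends holomorphically on $\Sigma$.*

**Proof.** The surface $C\setminus\Sigma$ retracts onto a wedge of circles. Of these, $g$ map to the generators of $F$ and the others map to $1$. Hence $H=H_1(\Omega\setminus\tilde\Sigma,\mathbb Q)$ is a free $\mathbb Q[F]$-module.

For a finite-dimensional unipotent representation $V$, consider the period map
$$H^0(C,K_C(\Sigma)\otimes V)\longrightarrow\operatorname{Hom}_F(H,V).$$
Both sides are exact in $V$, the left one because $H^1(C,K_C(\Sigma))=0$. For $V=\mathbb C$ the map is bijective, by the classical description of differentials of the third kind through residues and $A$-periods. It is therefore bijective for all $V$. Now let $V$ exhaust the unipotent functions on $F$.

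As $\Sigma$ moves, the left side forms a holomorphic vector bundle and the period map is holomorphic. $\square$

Let $\phi:F\to\mathbb Q$ be unipotent and let $a,b\in\Omega$. We define $\theta_\phi(x;a,b)$ by its periods over closed curves $c$:
$$\oint_c\theta_\phi(x;a,b)=2\pi i\sum_{\gamma\in F}\phi(\gamma)\;c\cdot\gamma[a,b].\tag{2.1}$$
The intersection number is normalized to be $+1$ for a small positive circle around the end of a path. It does not depend on the path $[a,b]$, because $\Omega$ is planar. Each $\gamma$ contributes residue $\phi(\gamma)$ at $\gamma b$ and $-\phi(\gamma)$ at $\gamma a$. The form is additive under concatenation of paths, and
$$\theta_\phi(\delta x;a,b)=\theta_{\phi(\delta\,\cdot)}(x;a,b),\qquad\theta_\phi(x;\delta a,\delta b)=\theta_{\phi(\cdot\,\delta^{-1})}(x;a,b),\qquad\theta_1(x;a,\gamma_Ia)=\omega_I(x).\tag{2.2}$$

**Lemma 2.2.** *Put $\phi^\vee(\gamma)=\phi(\gamma^{-1})$. Then $\alpha_\phi=\theta_\phi(x;p,y)+\theta_{\phi^\vee}(y;p,x)$ belongs to $\mathcal A_2$. Its residue along $x=\gamma y$ is $\phi(\gamma)$.*

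**Proof.** Both terms are meromorphic on $\Omega^2$ by Lemma 2.1. To see this near $Fp$, use additivity to replace $p$ by a generic point. Locally their sum is a holomorphic form plus constant multiples of $d\log$ of the equations of the polar divisors. Hence $d\alpha_\phi$ is holomorphic. By (2.2) and additivity, $\alpha_\phi$ is unipotent.

For fixed $y$, view $d\alpha_\phi$ as a unipotent form in $x$. Its periods vanish, because the periods of the first term are locally constant in $y$ and the second term is single-valued in $x$. So $d\alpha_\phi=0$ by Lemma 2.1.

Finally, $H_1(X_2)$ is generated by loops along which one variable is fixed. The periods are therefore in $2\pi i\mathbb Q$. $\square$

For $\phi=1$ we have $\alpha_1=d\log e$, where
$$e(x,y)=\frac{E(x,y)}{E(x,p)E(p,y)} .$$
By the standard properties of the prime form [16], $e$ is an antisymmetric meromorphic function on $\Omega^2$, and
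$$e(x,y)\sim t_p(x)^{-1}\ \text{ as }x\to p,\qquad e(\gamma_Ix,y)=e^{u_I(y)}e(x,y).\tag{2.3}$$

### 2.2 Restriction and Fay identities

We use two kinds of divisors $D$. The first is $z_k=a$ with $a\in\tilde S$, with equation $t=t_a(z_k)$. The second is $z_n=z_{n-1}$, with equation $t=e(z_n,z_{n-1})$. Set
$$r_D(\alpha)=\big(\alpha-\operatorname{Res}_D(\alpha)\,d\log t\big)\big|_D .$$
This maps $\mathcal A_n$ to $\mathcal A_{n-1}$. In the second case note that $d\log t\in\mathcal A_n$, and that the divisors $z_n=\gamma z_{n-1}$ with $\gamma\neq1$ do not meet $D$.

The map $r_D$ respects wedge products. Indeed, it extends to all logarithmic forms by $d\log t\wedge\mu+\mu'\mapsto\mu'|_D$.

Fix $a\in\tilde S$. Let $r_a$ be the restriction to $z_n=a$, and let $\mathcal E\subset\mathcal A_n$ be its kernel. Then $\mathcal A_n=\mathcal A_{n-1}\oplus\mathcal E$. The next statement is the version of the Fay identities of [2, 14] that we need.

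**Proposition 2.3.**

1. *Restriction to any fibre of $X_n\to X_{n-1}$ identifies $\mathcal E$ with the unipotent forms on that fibre with simple poles and periods in $2\pi i\mathbb Q$.*
2. *The groups $H_1$ of the fibres, with rational coefficients, form a trivial local system.*
3. *We have $\mathcal E\wedge\mathcal E\subset\mathcal A_{n-1}\wedge\mathcal E$, and $\mathcal A_n^k=\mathcal A_{n-1}^k\oplus(\mathcal A_{n-1}^{k-1}\otimes\mathcal E)$.*

**Proof.** (1) The residues of such a form at the points $\gamma z_j$ define a rational unipotent function $\phi_j(\gamma)$. Subtracting the restrictions of the $\alpha_{\phi_j}(z_n,z_j)$ leaves an element of $\mathcal A_1$. So the form extends to $\mathcal A_n$, and after subtracting its image under $r_a$ the extension lies in $\mathcal E$.

If $\alpha\in\mathcal E$ vanishes on one fibre, its periods vanish on every fibre. By Lemma 2.1 it then vanishes on every fibre. Being closed, it comes from the base, so $\alpha=r_a\alpha=0$.

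(2) By (1), the unipotent classes are invariant under monodromy. They separate the elements of the free $\mathbb Q[F]$-module $H_1$, because the powers of the augmentation ideal of a free group intersect in zero.

(3) Let $\alpha,\alpha'\in\mathcal E$. Contract $\alpha\wedge\alpha'$ with a lift of a tangent vector of the base and restrict to the fibre. The result does not depend on the lift. Choosing the lift locally tangent to the polar divisor shows that it has simple poles. It is also unipotent of bounded order. Therefore
$$\alpha\wedge\alpha'=\sum_k\eta_k\wedge\theta_k+\mu,$$
where the $\theta_k\in\mathcal E$ are finitely many and independent, the $\eta_k$ are 1-forms on $X_{n-1}$, and $\mu$ does not involve $dz_n$.

We check that $\eta_k\in\mathcal A_{n-1}$. Up to sign, $2\pi i\,\eta_k$ is the fibre integral of $\alpha\wedge\alpha'$ over a rational cycle dual to $\theta_k$. By (2), $\eta_k$ is thus closed with periods in $2\pi i\mathbb Q$.

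Near a generic point of a polar divisor of the base, this cycle is a combination of small circles and of loops that avoid the colliding punctures. The circles give residues of $\alpha\wedge\alpha'$, which are logarithmic forms. The other loops also give at most simple poles.

The tensor $\sum\eta_k\otimes\theta_k$, with $\theta_k$ taken in $\mathcal A_n/\mathcal A_{n-1}$, depends $F^n$-equivariantly on $\alpha\wedge\alpha'$. This tensor and the $\theta_k$ are unipotent, so the $\eta_k$ are unipotent too.

Now $\mu$ is closed and does not involve $dz_n$, so it comes from the base. Applying $r_a$ gives $\mu=0$. The sum in (3) is direct because, by (1), a basis of $\mathcal E$ stays independent over $\mathbb C$ on every fibre. $\square$

### 2.3 The form dual to a domain

Let $h$ be a function or multi-differential that is unipotent in all variables. Write $h(\gamma^{-1}z_k)=\sum_j\phi_j(\gamma)h_j(z_k)$ with finitely many rational unipotent $\phi_j$, and set
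$$\operatorname{Av}_k(h)=\sum_jh_j\;\overline{\theta_{\phi_j}(z_k;a_k,z_k^+)}.$$
In a Schottky coordinate this stands for the average of
$$h\cdot\overline{d_{z_k}\log\frac{z_k-z_k^+}{z_k-a_k}}$$
over $F$, but no convergence is required.

By (2.2), $\operatorname{Av}_k(h)$ is invariant in $z_k$ and unipotent in the other variables. The operator $\operatorname{Av}_k$ commutes with multiplication by invariant functions, and with integration over $z_l\in C$ for $l>k$. We define
$$\overline{\nu_\Delta}=\operatorname{Av}_1\cdots\operatorname{Av}_n(1).$$
Each term of $\nu_\Delta$ is a product whose $k$-th factor is a form in $z_k$ depending only on $z_1,\dots,z_k$. By Proposition 2.3(1), $\nu_\Delta$ therefore lies in $\mathcal A_n^n$.

**Lemma 2.4.** *The form $\nu_\Delta$ is the only element of $\mathcal A_n^n$ whose period over each $n$-cycle of $X_n$ is $(2\pi i)^n$ times the intersection number of that cycle with $\sum_{\gamma\in F^n}\gamma\Delta$. If each $z_k$ lies on the loop $B_{J_k}$, then the sum of the $\nu_\Delta$ over all orderings is $\prod_k\omega_{J_k}(z_k)$.*

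**Proof.** The fibres have the homotopy type of graphs. By Proposition 2.3(2), $H_n(X_n,\mathbb Q)$ is spanned by iterated tubes $c_1\times\dots\times c_n$ of fibre cycles. Parts (1) and (3) show that the periods over these tubes determine an element of $\mathcal A_n^n$. We orient intersections so that they multiply in tubes.

By (2.1), integration over $c_k$ turns the $k$-th average into a finite sum over $\gamma\in F$ and over the signed points of $c_k\cap\gamma[a_k,z_k^+]$. At such a point, the summand is the period in the later variables evaluated at $\gamma^{-1}z_k$. Descending induction on $k$ identifies the total with the stated intersection number.

This characterization does not depend on the numbering of the points. The domains of all orderings add up to the product of the loops, whose dual is $\prod\omega_{J_k}(z_k)$ by (2.2). $\square$

For example, let $g=1$ and $\Delta=\{0<z_2<z_1<\tau\}$. If $f_1$ is the logarithmic derivative of the odd theta function, then
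$$\nu_\Delta=2\pi i\,\big(f_1(z_2-z_1)-f_1(z_2)+f_1(z_1)+\pi i\big)\,dz_1dz_2 .$$
This is an elliptic form of the kind proposed in [18].

## 3. Polylogarithms and their single-valued partners

### 3.1 Words and primitives

Let $\mathcal B_n$ be the shuffle algebra of integrable words in $\mathcal A_n$. These are the tensors that vanish when two adjacent letters, in any position, are replaced by their wedge product.

Splitting off the first letter defines $d:\mathcal B_n\to\mathcal A_n\otimes\mathcal B_n$. By the Leibniz rule it extends to a differential on $\mathcal A_n^\bullet\otimes\mathcal B_n$. Every closed element of degree one is the differential of a unique word without constant term. On $\mathcal B_n$ we write $d=d'+d''$ according to $\mathcal A_n=\mathcal A_{n-1}\oplus\mathcal E$. The map $r_a$ acts letter by letter and commutes with $d$.

**Lemma 3.1.** *For $\theta\in\mathcal E$ and $w\in\mathcal B_n$ there is $W\in\mathcal B_n$ with $d''W=\theta\otimes w$ and $r_aW=0$.*

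**Proof.** We first show that a closed element $\sum\eta_i\otimes w_i$ of $\mathcal A_{n-1}^k\otimes\mathcal B_n$ lies in $\mathcal A_{n-1}^k\otimes\mathcal B_{n-1}$. Take the $\eta_i$ independent. Proposition 2.3(3) gives $d''w_i=0$. Hence $dw_i$ is again a closed element of this kind, with shorter words, and we conclude by induction.

Now argue by induction on the length of $w$. By Proposition 2.3(3),
$$d(\theta\otimes w)=\sum_i\eta_i\wedge\theta_i\otimes w_i$$
with $\eta_i\in\mathcal A_{n-1}$, $\theta_i\in\mathcal E$ and $w_i$ shorter than $w$. Choose $W_i$ for $(\theta_i,w_i)$, and put $\chi=\theta\otimes w+\sum\eta_i\otimes W_i$.

Then $d\chi=-\sum\eta_i\wedge d'W_i$ is a closed element of $\mathcal A_{n-1}^2\otimes\mathcal B_n$. By the first paragraph, $d\chi=r_a\,d\chi=d\,r_a\chi=0$. So $\chi=dW$ for a word $W$ without constant term, and this $W$ has both properties. $\square$

### 3.2 Single-valued solutions

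Let $\overline Y_n$ be the compactification of $X_n/F^n$ by stable curves [19]. We use the following standard facts.

- It is smooth, projective and birational to $C^n$.
- Its boundary is a normal crossing divisor with components $D_K$. We write $t_K$ for their local equations.
- The equation $z_i=z_j$ pulls back to $\prod_{K\ni i,j}t_K$.
- The map $\overline Y_n\to\overline Y_{n-1}$ is a family of nodal curves, and the $D_{\{n,j\}}$ are disjoint sections in its smooth locus.

We write $\overline X_n$ for its covering with group $F^n$.

A *system* is a strictly triangular matrix $\alpha$ with entries in $\mathcal A_n$ such that $\alpha\wedge\alpha=0$. A *holomorphic solution* is a vector with $df=\alpha f$. A *tame solution* is a vector of tame functions with $\partial f=\alpha f$.

**Proposition 3.2.**

1. *A tame function with $\partial f=0$ is constant.*
2. *The tame solutions of a system of size $m$ form a space of dimension $m$. Locally on $\overline X_n$ they are polynomials in the $\log|t_K|^2$ with real-analytic coefficients.*

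**Proof.** For every finite-dimensional unipotent representation $V$ of $F^n$, the natural map
$$H^i(F^n,V)\longrightarrow H^i(\overline Y_n,\mathcal O\otimes V)\tag{3.1}$$
is bijective. For $V=\mathbb C$ and $n=1$, this holds because an abelian differential with zero $A$-periods vanishes. The Künneth formula and birational invariance give all $n$, and the five lemma gives all $V$.

For (1), the function $\bar f$ is holomorphic with logarithmic growth, so it extends to $\overline X_n$. It is constant by (3.1) with $i=0$.

The case $i=1$ shows, by induction on the rank, that every iterated extension of trivial line bundles on $\overline Y_n$ comes from a unipotent representation of $F^n$. For curves this is known from [17].

For (2), first take a finite-dimensional subspace of $\mathcal B_n$ that contains $1$ and is stable under $d$ and $F^n$. It defines a system with $\gamma^*\alpha=\rho(\gamma)\alpha\rho(\gamma)^{-1}$, where $\rho$ is unipotent and triangular in the same basis. This gives a unipotent local system on $X_n/F^n$.

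The complex conjugate local system is also unipotent. Its canonical extension [11] to $\overline Y_n$ is an iterated extension of trivial line bundles. It therefore comes from a unipotent representation $\rho'$ of $F^n$, and is trivialized on $\overline X_n$. Let $L$ and $L'$ be fundamental matrices of the two connections, chosen with conjugate monodromy, and put
$$\mathcal L=L\,\overline{L'}^{\,-1}.$$
This matrix is single-valued on $X_n$ and satisfies
$$\partial\mathcal L=\alpha\mathcal L,\qquad\gamma^*\mathcal L=\rho(\gamma)\,\mathcal L\;\overline{\rho'(\gamma)}^{\,-1}.$$

Both connections are logarithmic with nilpotent residues. Locally, $L=H\prod t_K^{R_K}$ with $H$ holomorphic and invertible and with commuting nilpotent $R_K$. Since the monodromies are conjugate, $L'=H'\prod t_K^{-\overline{R_K}}$. Thus
$$\mathcal L=H\prod_K|t_K|^{2R_K}\;\overline{H'}^{\,-1}.$$
So $\mathcal L$ and $\mathcal L^{-1}$ are tame. By (1), the columns of $\mathcal L$ form a basis of the tame solutions.

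For an arbitrary system, the entries of the tensors $\alpha^{\otimes r}$ are integrable words. They lie in a subspace of the kind just treated. Choose a tame solution for that subspace with value $1$ on the empty word, and evaluate it on $\sum_r\alpha^{\otimes r}$. This gives a unitriangular tame fundamental matrix. $\square$

### 3.3 Regularized limits

In the next two lemmas, $\mathbf f=(f,f^{\rm sv})$ consists of a holomorphic and a tame solution of the same system $\alpha$. Changing a branch of $\log t$ multiplies a regularized limit of $\mathbf f$ by a power of $(e^{2\pi iR},1)$, with $R$ rational and nilpotent. This matrix has entries in $\mathcal R$, so such choices never matter.

**Lemma 3.3.** *Let $D$ and $t$ be as in Section 2.2, and put $R=\operatorname{Res}_D\alpha$. Then*
$$f=t^R\operatorname{Reg}_Df+O(|t|^{3/4}),\qquad f^{\rm sv}=|t|^{2R}\operatorname{Reg}_Df^{\rm sv}+O(|t|^{3/4}).$$
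*The two limits are a holomorphic and a tame solution of $r_D\alpha$.*

**Proof.** Write $f^{\rm sv}=\sum_kf_k\log^k|t|^2$, and expand $f$ in the same way. The normal component of the equation gives $f_k|_D=R^kf_0|_D/k!$. The tangential components give the restricted system. Logarithmic growth along $D$ follows from Proposition 3.2(2), because $t$ is locally a unit times a Laurent monomial in the $t_K$.

It remains to prove unipotence. If $\gamma$ preserves $D$, then $\log|\gamma^*t/t|^2$ is an affine function of the $\operatorname{Re}u_I$ by (2.3), and so is unipotent. Consider the finite-dimensional module spanned by the translates of the entries of $f^{\rm sv}$. The map taking the coefficient of $\log^k|t|^2$ on $D$ commutes with $\gamma$, up to higher coefficients multiplied by unipotent functions. A function that is unipotent modulo unipotent functions is unipotent. Descending induction on $k$ finishes the proof. $\square$

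**Lemma 3.4.** *Let $x,y$ be two of the variables, and let $a,a'\in\tilde S$. The limits*
$$\operatorname{Reg}_{y\to a'}\operatorname{Reg}_{x\to a}\mathbf f\qquad\text{and}\qquad\operatorname{Reg}_{x\to a}\operatorname{Reg}_{y\to a'}\mathbf f$$
*differ by a unitriangular matrix with entries in $\mathcal R$. If $a=a'$, the same holds for $\operatorname{Reg}_{y\to a}\operatorname{Reg}'_{x\to y}\mathbf f$, where the prime indicates the equation $t_a(x)-t_a(y)$.*

**Proof.** If $a$ and $a'$ have different images in $C$, the divisors cross normally and the limits agree. Otherwise use $t_a(x)$ and $t_{a'}(y)$ as coordinates, still called $x$ and $y$. The poles of $\alpha$ are then $x=0$, $x=y$ and $y=0$.

Put $x=vy$ and take the regularized limit $y\to0$ at fixed $v$. We obtain two solutions of the KZ system
$$R_0\frac{dv}v+R_1\frac{dv}{v-1},$$
where $R_0,R_1$ are rational and strictly triangular. Monomial changes of coordinates preserve constant terms. Hence the regularized values at $v=0,\infty,1$ are the three limits in the statement.

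The second solution is single-valued with logarithmic growth on $\mathbb P^1\setminus\{0,1,\infty\}$. By Liouville's theorem it is Brown's single-valued solution [6] applied to a vector independent of $v$.

The connection matrices of the first solution are products of Drinfel'd associators and of factors $e^{\pm\pi iR}$. By the definition of $\zeta^{\rm sv}$ [8], those of Brown's solution are obtained from them by $\zeta\mapsto\zeta^{\rm sv}$ and $\pi i\mapsto0$. $\square$

The *corner value* of a function is obtained by taking $\operatorname{Reg}_{z_n\to a_n}$ first and $\operatorname{Reg}_{z_1\to a_1}$ last. By triangularity and Proposition 3.2, a system has exactly one holomorphic solution near $\Delta$, and exactly one tame solution, with a prescribed corner value.

**Definition 3.5.** We denote by $\mathcal P_n$ the $\mathcal R$-span of the entries of all pairs of solutions $\mathbf f$ whose corner value lies in $\mathcal R$.

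Equivalently, $\mathcal P_n$ is spanned by $1$ and the pairs $(L(w),\mathcal L(w))$ attached to non-empty words $w\in\mathcal B_n$, normalized to have corner value zero. Tensor products of systems make it an algebra, and $\mathcal P_0=\mathcal R$.

**Proposition 3.6.**

1. *The algebra $\mathcal P_n$ contains $(\log e,\log|e|^2)(z_i,z_j)$. It also contains $\big(\int_p^{z_i}\theta,\ 2\operatorname{Re}\int_p^{z_i}\theta\big)$ for $\theta\in\mathcal A_1$, regularized at $p$.*
2. *For $\mathbf f\in\mathcal P_n$ and $\theta\in\mathcal E$, there is $\boldsymbol\Psi\in\mathcal P_n$ with $\partial\boldsymbol\Psi=\mathbf f\,\theta$ along the fibres.*
3. *The regularized limits $z_n\to a_n$ and $z_n\to z_n^+$ map $\mathcal P_n$ to $\mathcal P_{n-1}$.*

**Proof.** Suppose that a complete iterated limit of $\mathbf f$ at points of $\tilde S$ lies in $\mathcal R$. By Lemma 3.4 this remains true if we change the order of the limits.

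It also remains true if we move one limit point from $a$ to $b$ along a path $\beta$. To see this, take that limit last. By Lemma 3.3, the other limits leave a pair of solutions of a system in one variable. Its values at $a$ and $b$ differ by a matrix whose entries are rational combinations of the $(\zeta_\beta(w),\zeta_\beta^{\rm sv}(w))$.

This proves (1), since by (2.3) the pairs listed there have iterated limit in $(\pi i\mathbb Q,0)$ at $p$. Part (2) is Lemma 3.1.

For (3), Lemma 3.3 reduces the claim to showing that the corner value of the limit lies in $\mathcal R$. For $z_n\to a_n$ this is the definition. If $z_n^+\in\tilde S$, we move the limit point along the arc of $z_n$.

If $z_n^+=z_{n-1}$, Lemma 3.4 gives the claim for $\operatorname{Reg}'$. The two regularizations are related by
$$\operatorname{Reg}\mathbf f=\exp(-R\boldsymbol\lambda)\operatorname{Reg}'\mathbf f,\qquad\boldsymbol\lambda=\operatorname{Reg}'(\log e,\log|e|^2).$$
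The corner value of $\boldsymbol\lambda$ lies in $\mathcal R$ by (1) and Lemma 3.4. Since corner values are multiplicative, the claim follows. $\square$

## 4. String integrals

### 4.1 The propagators

Let $\deg_I(\gamma)$ be the exponent sum of $\gamma_I$ in $\gamma$. By Lemma 2.1 there is $\theta^\circ\in\mathcal A_1$ with poles only in $Fp$ and with period $-2\pi i\deg_I(\gamma)/g$ on $\gamma A_I$. It satisfies $\gamma_J^*\theta^\circ=\theta^\circ-\omega_J/g$. The residue theorem on a fundamental domain shows that all its residues equal $1$.

Put $\ell(x)=\int_p^x\theta^\circ$ and $c_J=\zeta_{B_J}(\theta^\circ)+T_{JJ}/2g$. We define
$$h(x)=\ell(x)+\frac1{2g}\,u(x)^tT^{-1}u(x)-c^tT^{-1}u(x),$$
$$P(x,y)=\log e(x,y)-u(x)^tT^{-1}u(y)+h(x)+h(y).\tag{4.1}$$
By (2.3) and the choice of $c$, the function $P$ is periodic along the $B$-cycles modulo $2\pi i\mathbb Q$.

Let $G$ be obtained from (4.1) by replacing each of $\log e$, $u$, $\ell$, $c$ and $T$ with twice its real part. By Proposition 3.6(1), $(P,G)(z_i,z_j)\in\mathcal P_n$. Its proof also covers $j\in S$.

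The same periodicity computation shows that $G$ is $F^2$-invariant. It is symmetric and its singularities at $p$ cancel, so its only singularity is $\log|x-y|^2$. Off the diagonal,
$$\partial_x\bar\partial_xG=\frac1g\sum_{I,J}(T+\overline T)^{-1}_{IJ}\;\omega_I\wedge\overline{\omega_J}.$$
Hence $G$ is the Arakelov Green function up to an additive constant. Section 5.1 deals with this constant.

**Remark 4.1.** Shifting $\log e$, $u$, $\ell$ or $c$ by constants in $\pi i\mathbb Q$ does not change $G$, and everything below allows such shifts. In particular, the branches of $P$ on $\Delta$ are arbitrary.

### 4.2 Integration over one point

Let $x=z_n$, $a=a_n$ and $b=z_n^+$. Let $s''$ denote the variables $s_{nj}$, and put
$$\boldsymbol\kappa=(\kappa,\kappa^{\rm sv})=\exp\sum_js_{nj}\,(P,G)(x,z_j).$$

**Proposition 4.2.** *Let $\mathbf f\in\mathcal P_n$ and $\theta\in\mathcal E$. The integrals over $x$,*
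$$W=\int_a^bf\,\theta\,\kappa,\qquad W^{\rm sv}=\frac1{2\pi i}\int_C\operatorname{Av}_n(f^{\rm sv}\theta)\,\kappa^{\rm sv},$$
*have Laurent expansions at $s''=0$, and the coefficients of $(W,W^{\rm sv})$ lie in $\mathcal P_{n-1}$.*

**Proof.** By Proposition 3.6(2), $\mathbf f\,\theta\,\boldsymbol\kappa$ has a fibrewise primitive $\boldsymbol\Psi\in\mathcal P_n[[s'']]$.

Let $c\in\{a,b\}$. Let $t$ be the equation of $x=c$, and let $\epsilon_c$ be the corresponding Mandelstam variable. By Lemma 3.3, the singular parts of $f\theta\kappa$ and $f^{\rm sv}\theta\kappa^{\rm sv}$ at $c$ are finite sums
$$t^{\epsilon_c}\sum_km_{c,k}\log^kt\;\frac{dt}t\qquad\text{and}\qquad|t|^{2\epsilon_c}\sum_km^{\rm sv}_{c,k}\log^k|t|^2\;\frac{dt}t .$$
By Proposition 3.6(3), $\mathbf m_{c,k}=(m_{c,k},m_{c,k}^{\rm sv})$ lies in $\mathcal P_{n-1}[[s'']]$. We claim that
$$(W,W^{\rm sv})=\Big[\operatorname{Reg}_c\boldsymbol\Psi-\sum_k\frac{(-1)^kk!}{\epsilon_c^{k+1}}\,\mathbf m_{c,k}\Big]_{c=a}^{c=b}.\tag{4.2}$$
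Together with Proposition 3.6(3), this proves the statement.

For $W$, cut the arc near each end at a point $t=t_0$. The middle part is entire in $s''$, and its Taylor series is the increment of $\Psi$. The end pieces are computed by
$$\int_0^{t_0}t^\epsilon\log^kt\;\frac{dt}t=\partial_\epsilon^k\Big(\frac{t_0^\epsilon}\epsilon\Big).$$
The errors are holomorphic near $s''=0$ and uniformly $O(|t_0|^{1/2})$. The total does not depend on the cuts, so we may take constant terms in $\log t_0$. This gives the first entry of (4.2).

For $W^{\rm sv}$, remove discs $|t|<r$ around all singular points. The series $\Theta=\operatorname{Av}_n(\Psi^{\rm sv})$ consists of invariant $(0,1)$-forms in $x$, so it descends to $C$. The kernel of $\operatorname{Av}_n$ is antiholomorphic and $\kappa^{\rm sv}$ is invariant. Hence
$$d\Theta=\operatorname{Av}_n(f^{\rm sv}\theta)\,\kappa^{\rm sv}.$$

By (2.1), the polar part of $\Theta$ is $\Psi^{\rm sv}d\bar t/\bar t$ at $b$ and $-\Psi^{\rm sv}d\bar t/\bar t$ at $a$. If $a$ and $b$ have the same image in $C$, these two terms occur in the same disc. All other singularities of $\Theta$ are logarithmic. By Stokes' theorem, the integral outside the discs has constant term $\operatorname{Reg}_b\Psi^{\rm sv}-\operatorname{Reg}_a\Psi^{\rm sv}$.

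Inside the discs we use
$$\frac1{2\pi i}\int_{|t|<r}|t|^{2\epsilon}\log^k|t|^2\;\frac{dt\wedge d\bar t}{|t|^2}=-\partial_\epsilon^k\Big(\frac{r^{2\epsilon}}\epsilon\Big),$$
with errors of the same kind as before. Taking constant terms in $\log r$ gives the second entry of (4.2). $\square$

### 4.3 The general case

**Proof of Theorem 1.3.** A partial integral need not be invariant under $F$. We therefore prove the theorem for every $(\xi,\xi^{\rm sv})\in\mathcal P_n\otimes\mathcal A_n^n$, with $\xi^{\rm sv}\overline{\nu_\Delta}$ replaced by $\operatorname{Av}_1\cdots\operatorname{Av}_n(\xi^{\rm sv})$. The two expressions agree when $\xi^{\rm sv}$ is invariant.

*Convergence and continuation.* By Proposition 3.2(2), the integrand of $J$ is locally on $\overline Y_n$ a finite sum of terms
$$\varphi\cdot\prod_K|t_K|^{2s_K-2}\log^{k_K}|t_K|^2,\tag{4.3}$$
where $\varphi$ is a smooth top form, entire in $s$. So $J$ converges when all $\operatorname{Re}s_K>0$. Subtracting the values of $\varphi$ at $t_K=0$ continues it to a neighbourhood of $s=0$, with poles of finite order along the hyperplanes $s_K=0$.

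The same argument applies to $I$. Blow up the collision faces of the product of simplices $\Delta$ to obtain a manifold with corners. By our assumption on tangent directions, each vanishing difference $z_i-z_j$ becomes a monomial in the boundary coordinates times a smooth non-vanishing function. The integrand then has the form (4.3) with real $t_K$ and exponents $s_K-1$.

*Induction on $n$.* The case $n=0$ is $\mathcal P_0=\mathcal R$. For $n\ge1$, Proposition 2.3(3) lets us assume that $(\xi,\xi^{\rm sv})=\mathbf f\,\omega'\wedge\theta$ with $\omega'\in\mathcal A_{n-1}^{n-1}$ and $\theta\in\mathcal E$.

Write $s=(s',s'')$. Integration over $z_n$ commutes with $\operatorname{Av}_1,\dots,\operatorname{Av}_{n-1}$. By Fubini's theorem, for $\operatorname{Re}s>0$ the pair $(I,J)$ is thus the pair of $(n-1)$-point integrals with variables $s'$ and integrand $(W,W^{\rm sv})\,\omega'$.

Now fix $s'$ with $\operatorname{Re}s'>0$, and let $s''$ be small. Then $\operatorname{Re}s_K>0$ except possibly for $K=\{n,j\}$. These divisors are disjoint sections, and near each of them $t_K$ is a coordinate on the fibre of $\overline Y_n\to\overline Y_{n-1}$.

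Subtracting the value at $t_K=0$ in (4.3) leaves an integral that converges absolutely and uniformly near $s''=0$. The subtracted term is integrated explicitly in $t_K$, and converges uniformly on the base. The same holds at the two end faces of $\Delta$. Hence Laurent coefficients in $s''$ can be taken under the integral over $z_1,\dots,z_{n-1}$.

By Proposition 4.2, each Laurent coefficient of $(I,J)$ in $s''$ is therefore a pair of $(n-1)$-point integrals to which the induction hypothesis applies.

*Taylor coefficients.* Let $\mathbf g(s')$ be a Taylor coefficient in $s''$ of $\prod s_K^N\cdot(I,J)$. It is holomorphic at $s'=0$, and it is a finite $\mathbb Q[s']$-combination of the Laurent coefficients above. So $Q\mathbf g\in\mathcal R[[s']]$ for some non-zero $Q\in\mathbb Q[s']$.

Multiplication by $Q$ is injective on power series with coefficients in any $\mathbb Q$-vector space. Applying this to pairs of functions modulo $\mathcal R$ gives $\mathbf g\in\mathcal R[[s']]$.

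Finally, all rational structure constants used in this procedure are determined by periods and residues of forms with prescribed cohomology classes. They do not depend on the complex structure, so the same polynomial is obtained on the whole Teichmüller space. $\square$

## 5. Consequences

### 5.1 Modular graph tensors

**Proof of Corollary 1.4.** Take the loops $B_J$ as arcs, and take $\xi=\xi^{\rm sv}=\prod\omega_{I_k}(z_k)$. Since $\xi$ has no poles, both integrals converge near $s=0$ and can be expanded under the integral sign.

Sum over the orderings, using Lemma 2.4, and extract the monomial in $s$ corresponding to $\Gamma$. This gives a non-zero rational multiple of $(B_\Gamma,D_\Gamma)$. The only paths used in Proposition 3.6 and in (4.1) are the $B_J$. $\square$

Applied to the graph with one edge, this shows that the mean of $G$ for the Arakelov measure is the second entry of an element of $\mathcal R$. We may subtract this element from $(P,G)$. All our statements therefore hold for the Green function of mean zero as well.

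### 5.2 A double-copy formula

Let $S=\{p\}$ and $U=\mathbb C\langle\langle x_I,y_I\rangle\rangle$, and put $\rho(\gamma_I)=e^{x_I}$. Let $\mathsf K$ be the $U$-valued form with period $2\pi i\,\rho(\gamma)y_I\rho(\gamma)^{-1}$ on $\gamma A_I$. This is a version of Enriquez's connection [15].

The elements $\operatorname{ad}_{x_{I_1}}\cdots\operatorname{ad}_{x_{I_r}}y_J$ generate a free algebra, and their coefficients in $\mathsf K$ form a basis of $\mathcal A_1$. Hence the solution of $dL=\mathsf KL$ with $\operatorname{Reg}_pL=1$ is the generating series of all $L(w)$.

For $c\in\pi_1(C\setminus p)$, write $L(cz)=\rho(c)L(z)M(c)$. Then $\rho(c)M(c)$ is the generating series of the $\zeta_c(w)$, and
$$M(A_I)=1+2\pi i\,y_I+\cdots,\qquad M(B_I)=1-x_I+\sum_JT_{IJ}\,y_J+\cdots.$$
The linear terms are independent. So there is a unique continuous automorphism $\sigma$ of $U$ with $\sigma(\overline{M(c)})=M(c)$ for all $c$. The construction follows Brown's [6]; for related ones in positive genus see [4, 21].

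**Proposition 5.1.** *The generating series of the $\zeta_c^{\rm sv}(w)$ is $\rho(c)\,\sigma(\rho(c))^{-1}$.*

**Proof.** The series $\mathcal L=L\,\sigma(\overline L)^{-1}$ satisfies $\partial\mathcal L=\mathsf K\mathcal L$ and
$$\mathcal L(cz)=\rho(c)\,\mathcal L(z)\,\sigma(\rho(c))^{-1}.\tag{5.1}$$
It is therefore single-valued on $X_1$ and tame. Since $\operatorname{Reg}_p\mathcal L=1$, it is the generating series of the $\mathcal L(w)$. Now let $z\to p$ in (5.1). $\square$

**Proof of Corollary 1.5.** Solve for $\sigma$ degree by degree. Its coefficients are polynomials in $(2\pi i)^{-1}$ and in the coefficients of $M(A_I)$, $M(B_I)$ and their conjugates. Combine this with Proposition 5.1, Theorem 1.3 and Corollary 1.4. $\square$

### 5.3 Back to genus one

We check that at the cusp our substitution becomes the one predicted in [5, 18].

**Proposition 5.2.** *Let $g=1$ and $S=\{0\}$, and take the arc $[0,\tau]$. As $\operatorname{Im}\tau\to\infty$ with $\operatorname{Re}\tau$ bounded, each open string coefficient in Theorem 1.3 equals a Laurent polynomial in $T$ up to exponentially small terms. Its coefficients can be written as polynomials in MZVs and $\pi i$ in such a way that*
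$$\zeta(\mathbf k)\mapsto\zeta^{\rm sv}(\mathbf k),\qquad\pi i\mapsto0,\qquad T\mapsto-4\pi\operatorname{Im}\tau$$
*gives the Laurent polynomial of the closed string coefficient.*

**Proof.** It suffices to treat the pairs $(\zeta_B(w),\zeta_B^{\rm sv}(w))$. Use the coordinate $v=e^{2\pi iz}$ on $\Omega=\mathbb C^*$, with $t_p=1-v$. Put $q=e^T$ and $y_m=e^{mx}ye^{-mx}$. Comparing periods gives
$$\mathsf K=y_0\frac{dv}v+\sum_{m\le0}(y_{m-1}-y_m)\,d\log(1-q^{-m}v)+\sum_{m\ge1}(y_{m-1}-y_m)\,d\log(1-q^m/v).$$
On the annulus $|q|^{1/2}\le|v|\le|q|^{-1/2}$, this differs by $O(|q|^{1/2})\,dv/v$ from the KZ form
$$y_0\,\frac{dv}v+(y_{-1}-y_0)\,d\log(1-v).$$
Let $L_0$ be the KZ solution normalized at $1$. Write $\approx$ for equality of each coefficient up to $O(|q|^{1/3})$.

Then $L\approx L_0\approx v^{y_0}Z_0$ on the inner circle, and $L\approx L_0\approx v^{y_{-1}}Z_\infty$ on the outer circle. Here $Z_0$ and $Z_\infty$ are KZ connection matrices, for the branches determined by $B$. The relation $L(qv)=e^xL(v)M(B)$ gives
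$$M(B)\approx Z_\infty^{-1}e^{-x}e^{Ty_0}Z_0 .$$
On loops inside the annulus, $M$ is approximated by the monodromy of $L_0$.

Let $\sigma_0$ be the automorphism defined by these asymptotic monodromies. Its coefficients are polynomials in $T$ and $\overline T$, and $\sigma\approx\sigma_0$. Therefore $\mathcal L\approx L_0\,\sigma_0(\overline{L_0})^{-1}$ on both circles. The right side is single-valued with logarithmic growth, so it is Brown's solution. Equation (5.1) now gives
$$\sigma(e^{-x})\approx(Z_\infty^{\rm sv})^{-1}e^{-x}e^{(T+\overline T)y_0}Z_0^{\rm sv}.$$
The generating series of the $\zeta_B(w)$ and of the $\zeta_B^{\rm sv}(w)$ are $e^xM(B)$ and $e^x\sigma(e^{-x})$, which proves the claim. $\square$

## 6. Conclusions

Theorem 1.3 extends the genus zero relation between open and closed strings to every genus, for the integrals over the positions of the points. We mention three things that it does not settle.

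1. It concerns logarithmic forms with polylogarithmic coefficients. Correlators with higher-order poles must first be reduced to this class, and we have not proved that this is always possible.
2. The substitution is applied to the polynomial produced by the integration. We do not claim that every relation among the $\zeta_\beta(w)$ and classical MZVs passes to the single-valued values. Already at genus zero this is known only for motivic relations.
3. The integration over the moduli of the surface has not been performed. It remains open whether the integrated amplitudes satisfy a comparable relation.
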